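\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Symbolic powers via Teichm\"uller expansions]{Uniform bounds on symbolic
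powers in regular rings\\via Teichm\"uller expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A15; Secondary 13H05, 13F35, 13A35, 13B22}
\keywords{symbolic powers, regular rings, Witt vectors, integral closure,
$F$-thresholds}

\begin{abstract}
  We give an elementary proof of the containment $I^{(hn)} \subseteq I^n$, and
  of its two refinements involving products of symbolic powers, for all ideals
  in all regular rings.
  These results are due to Ein--Lazarsfeld--Smith, Hochster--Huneke,
  Takagi--Yoshida, and Johnson for rings containing a field, and to Ma--Schwede
  and Murayama in mixed characteristic, where the proofs depend on perfectoid
  geometry.
  Our proof uses a division algorithm for Witt vectors and the pigeonhole
  principle.
  It needs no big Cohen--Macaulay algebras, closure operations, test ideals, or
  theorems about perfectoid rings, and it does not quote any
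  Brian\c{c}on--Skoda theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}
For an ideal $I$ of a Noetherian ring $R$ and an integer $n \ge 1$, the
\textsl{$n$-th symbolic power} of $I$ is
\[
  I^{(n)} \coloneqq I^nR_U \cap R, \qquad \text{where} \qquad
  U = R - \bigcup_{\fp \in \Ass_R(R/I)} \fp.
\]
The purpose of this paper is to prove the following theorem using only textbook
algebra.
\begin{alphthm}\label{thm:a}
  Let $I$ be an ideal of a regular ring $R$, and denote by $h$ the maximum, over
  $\fp \in \Ass_R(R/I)$, of the analytic spread of $IR_\fp$.
  Then $I^{(hn)} \subseteq I^n$ for every $n \ge 1$.
\end{alphthm}
Ein, Lazarsfeld, and Smith \cite{ELS01} discovered this bound for smooth complex
varieties, and Hochster and Huneke \cite{HH02} proved it for regular rings
containing a field.
In mixed characteristic, Ma and Schwede \cite{MS18} treated radical ideals in
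excellent regular rings, and Murayama \cite{Mur,Mur22} proved the general case.
Our argument also gives the two sharper statements in \cite{Mur,Mur22}.
\begin{alphthm}\label{thm:b}
  Let $R$, $I$, and $h$ be as in Theorem \ref{thm:a}.
  If $n \ge 1$ and $s = s_1 + \cdots + s_n$ for integers $s_i \ge 0$, then
  \[
    I^{(s+nh)} \subseteq \prod_{i=1}^n I^{(s_i+1)}.
  \]
\end{alphthm}
\begin{alphthm}\label{thm:c}
  In the situation of Theorem \ref{thm:b}, suppose that $R$ is local with
  maximal ideal $\fm$. Then
  \[
    I^{(s+nh+1)} \subseteq \fm \cdot \prod_{i=1}^n I^{(s_i+1)}.
  \]
\end{alphthm}
For rings containing a field, Theorems \ref{thm:b} and \ref{thm:c} are due to
Johnson \cite{Joh14}, following \cite{HH02,HH07,TY08}.\medskip

The work closest to ours is \cite{Mur22}, which builds on an idea of Hochster
and Huneke \cite[p.\ 353]{HH02}.
Given $u \in I^{(hn)}$, Murayama finds a faithfully flat $R$-algebra $B$ that
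contains $u^{1/n}$ and in which a Brian\c{c}on--Skoda-type theorem holds.
That theorem gives $cu^{1/n} \in IB$ for some $c \in U$, flatness removes $c$,
and so $u \in I^nB \cap R = I^n$.
This deduction is short, but the existence of $B$ is deep.
In \cite{Mur22}, it comes from results of Heitmann \cite{Hei01}, R.G.
\cite{RG18}, and Jiang \cite{Jia21}, the last of which rests on Andr\'e's
perfectoid methods \cite{And18}.
One can now shorten the deduction by taking $B = \widehat{R^+}$ and quoting
Bhatt's theorem that this algebra is Cohen--Macaulay \cite{Bha}, together with
the Brian\c{c}on--Skoda theorem for it \cite{RVS,MMRGS}.
The proofs by test ideals \cite{MS18,Mur} likewise depend on \cite{And18} or
\cite{Bha}.\medskip

Our observation is that there is no need to adjoin a root of $u$.
Suppose $R$ is complete local with perfect residue field of characteristic $p$.
We adjoin only the $p$-power roots of a regular system of parameters, which
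gives a visibly free extension.
In a completion $B$ of this extension, $u$ can be expanded as
$\sum_j p^ju_j^\sharp$, where each $u_j^\sharp$ already has all its $p$-power
roots.
A division algorithm produces an expansion in which every $u_j^\sharp$ is as
small as $u$ for all valuations at once, up to an error that we can make as small
as we like.
We then run the argument above on the terms $u_j^\sharp$.
The Brian\c{c}on--Skoda step becomes the pigeonhole principle in a perfect ring,
and Krull's intersection theorem removes the errors.
Since the error bounds do not depend on $p$, equal characteristic zero follows
from the Lefschetz principle.

Three further ideas are borrowed, although we prove everything we need about
them.
The division algorithm (Lemma \ref{lem:stable}) is that of Kedlaya
\cite[Lemma 5.5]{Ked13} and Kedlaya--Liu \cite[Lemma 3.2.7]{KL}; it is closely
related to Scholze's approximation lemma \cite[Corollary 6.7]{Sch12}.
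The pigeonhole argument in Lemma \ref{lem:bs} goes back to Hochster and Huneke
\cite[Theorem 5.4]{HH90}, and that lemma is a relative of the
Brian\c{c}on--Skoda-type theorems in \cite{Hei01,MMRGS}.
Finally, we keep track of exponents with a variant of the $F$-thresholds of
Musta\c{t}\u{a}, Takagi, and Watanabe \cite{MTW05}.
As far as we know, the use of the division algorithm to avoid big
Cohen--Macaulay algebras and Andr\'e's flatness lemma in this problem is new.

\subsection*{Outline}
In \S\ref{sect:prelims}, we construct $B$ and prove Lemmas \ref{lem:stable} and
\ref{lem:bs}.
In \S\ref{sect:proofs}, we reduce to complete local rings, prove a version of
the theorems modulo a power of the maximal ideal (Proposition \ref{prop:main}),
and pass to the limit.

\subsection*{Conventions}
Rings are commutative and unital.
In Theorems \ref{thm:a}, \ref{thm:b}, and \ref{thm:c}, it is understood that
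$I \ne R$ and that the symbolic exponents are positive, so that all terms are
defined.

\section{Preliminaries}\label{sect:prelims}
\subsection{Integral closure}
We write $\overline{\fb}$ for the integral closure of an ideal $\fb$, and use two
standard facts.
\begin{enumerate}[label=$(\textup{\Roman*})$]
  \item\label{fact:val}
    In a Noetherian domain $D$, an element lies in $\overline{\fb}$ if and only
    if it lies in $\fb V$ for every discrete valuation ring $V$ with
    $D \subseteq V \subseteq \Frac(D)$ \cite[Theorem 6.8.3]{SH06}.
  \item\label{fact:red}
    In a Noetherian local ring with infinite residue field, an ideal of analytic
    spread at most $h$ has a reduction generated by $h$ elements
    \cite[Proposition 8.3.7]{SH06}.
\end{enumerate}

\subsection{Witt vectors and Gauss norms}\label{sect:witt}
Recall the following from \cite[Chapter II, \S\S4--6]{Ser79} or
\cite[\S1.1]{Ked15}.
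For a perfect ring $P$ of characteristic $p$, the ring of Witt vectors $W(P)$ is
the unique $p$-torsion-free, $p$-adically complete ring with $W(P)/(p) = P$.
The reduction map has a unique multiplicative section $a \mapsto [a]$, whose
image consists of the elements that are $p^e$-th powers for all $e$.
Each $y \in W(P)$ has a unique \textsl{Teichm\"uller expansion}
\[
  y = \sum_{j \ge 0} p^j[y_j], \qquad y_j \in P,
\]
and all of this is functorial in $P$.
In particular, $y_0$ is the reduction of $y$ modulo $p$.

For the rest of \S\ref{sect:prelims}, let $(R,\fm)$ be a complete regular local
ring of dimension $d \ge 1$ whose residue field $k$ is perfect of characteristic
$p > 0$.
By Cohen's structure theorem \cite[\S29]{Mat89}, there is a surjection onto $R$
from $\Lambda = W(k)[[x_1,\ldots,x_d]]$ sending the $x_j$ to generators of $\fm$.
Choose $\phi \in (x_1,\ldots,x_d)\Lambda$ with the same image as $p$.
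Since $\Lambda/(p-\phi)$ is regular local of dimension $d$, we have
$R = \Lambda/(p-\phi)$.
Set
\[
  \Lambda_\infty = \bigcup_{e \ge 0}
  W(k)[[x_1^{1/p^e},\ldots,x_d^{1/p^e}]]
  \qquad \text{and} \qquad
  P = \bigcup_{e \ge 0} k[[x_1^{1/p^e},\ldots,x_d^{1/p^e}]].
\]
The ring $\Lambda_\infty$ is free over $\Lambda$ on the monomials with all
exponents less than $1$, and $\Lambda_\infty/(p) = P$ is a perfect domain.
Hence the $p$-adic completion $A$ of $\Lambda_\infty$ is $W(P)$, and
$x_j = [x_j]$ in $A$.
Define the $R$-algebra
\[
  B \coloneqq A/(p-\phi),
\]
and write $a^\sharp \in B$ for the image of $[a]$, where $a \in P$.

Call an ideal $\fb \subseteq R$ \textsl{open} if it contains a power of $\fm$.
Such an ideal contains a power of $p$, so
$B/\fb B = \Lambda_\infty \otimes_\Lambda R/\fb$ is free over $R/\fb$.
In particular, $\fm B \ne B$.
Tensoring the injection $c\colon R/(\fb : c) \to R/\fb$ with this free module
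gives
\begin{equation}\label{eq:colon}
  (\fb B :_B c) = (\fb :_R c)B \qquad
  \text{for $\fb$ open and $c \in R$.}
\end{equation}

Let $\cV$ be the set of non-Archimedean absolute values $|\cdot|$ on $\Frac(P)$
that are at most $1$ on $P$ and satisfy
\[
  \rho \coloneqq \max\{|x_1|,\ldots,|x_d|\} < 1.
\]
Each of them defines a \textsl{Gauss norm} $\norm{y} \coloneqq \sup_j |y_j|$ on
$A$.
We regard $|a|$, $\norm{y}$, and $\rho$ as functions on $\cV$.
Unless an absolute value has been fixed, \emph{inequalities between such
functions are meant to hold on all of $\cV$.}
Clearly $|y_0| \le \norm{y} \le 1$, $\norm{[a]} = |a|$, and
$\norm{py} = \norm{y}$. Moreover,
\[
  \norm{y \pm z} \le \max\{\norm{y},\norm{z}\}
  \qquad \text{and} \qquad
  \norm{yz} \le \norm{y}\,\norm{z}.
\]
Indeed, fix $|\cdot| \in \cV$ with valuation ring $V$, which is perfect.
For $a \in V$, we have $\norm{y} \le |a|$ if and only if $y$ lies in the ideal
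$[a]W(V)$, and the values $|a|$ are dense in $[0,1]$.
Both inequalities follow, and they imply $\norm{\phi} \le \rho$.

\subsection{Stable lifts}
A \textsl{lift} of $f \in R$ is an element of $A$ with the same image in $B$ as
$f$.
\begin{definition}
  Let $L \ge 0$ be an integer.
  An element $y \in A$ is \textsl{$L$-stable} if
  $\norm{y} \le \max\{|y_0|,\rho^L\}$.
\end{definition}
\begin{lemma}[cf.\ {\cite[Lemma 3.2.7]{KL}}]\label{lem:stable}
  For every $L \ge 0$, every element of $R$ has an $L$-stable lift.
\end{lemma}
\begin{proof}
  Any preimage in $\Lambda$ is a $0$-stable lift.
  Given an $L$-stable lift $y = [y_0] + pz$, we show that the lift
  $y' = [y_0] + \phi z$ is $(L+1)$-stable.
  Fix $|\cdot| \in \cV$. Since $\norm{z} \le \norm{y}$, we have
  \[
    \norm{\phi z} \le \max\{\rho\,|y_0|,\rho^{L+1}\}.
  \]
  If $|y_0| \le \rho^{L+1}$, then $\norm{y'} \le \rho^{L+1}$.
  Otherwise $\norm{\phi z} < |y_0|$, so
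  $|y'_0| = |y_0 + \phi_0z_0| = |y_0| \ge \norm{y'}$.
\end{proof}

\subsection{A Brian\c{c}on--Skoda-type lemma}
Let $J = (f_1,\ldots,f_h) \subseteq R$, and let $K \ge 1$ be an integer.
Choose $K$-stable lifts $\tilde f_i$ of the $f_i$, let $g_i \in P$ be their
reductions modulo $p$, and set
\begin{equation}\label{eq:mu}
  \tilde J = (\tilde f_1,\ldots,\tilde f_h) \subseteq A
  \qquad \text{and} \qquad
  \mu = \max\{|g_1|,\ldots,|g_h|,\rho^K\}.
\end{equation}
Then $0 < \mu \le 1$ and $\norm{\tilde f_i} \le \mu$.
\begin{lemma}\label{lem:bs}
  Let $m \ge 0$ and $N \ge 1$ be integers, and set $\delta = dN/K$.
  If $y \in A$ satisfies $\norm{y} \le \mu^\lambda$ for a constant
  $\lambda > h+m+\delta$, then the image of $y$ in $B$ lies in
  $(J^{m+1} + \fm^N)B$.
\end{lemma}
\begin{proof}
  For real $\alpha$, let $F_\alpha \subseteq A$ be the ideal of all $y$ such
  that $\norm{y} \le \mu^\lambda$ for some constant $\lambda > \alpha$.
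  We claim that
  \begin{equation}\label{eq:skoda}
    F_\alpha \subseteq \tilde JF_{\alpha-1} + (x_1^N,\ldots,x_d^N) + pF_\alpha
    \qquad \text{whenever } \alpha \ge h+\delta.
  \end{equation}
  Substituting \eqref{eq:skoda} into its last term repeatedly gives
  $F_\alpha \subseteq \tilde JF_{\alpha-1} + (x_1^N,\ldots,x_d^N,p^N)$.
  Using this for $\alpha = h+m+\delta,\ldots,h+\delta$ gives
  $F_{h+m+\delta} \subseteq \tilde J^{m+1} + (x_1^N,\ldots,x_d^N,p^N)$, which
  proves the lemma.

  To prove \eqref{eq:skoda}, let $y \in F_\alpha$, and choose positive integers
  $v,w$ with $v/w > \alpha$ and $\norm{y} \le \mu^{v/w}$.
  Choose $e$ such that $D = k[[x_1^{1/p^e},\ldots,x_d^{1/p^e}]]$ contains $y_0$
  and the $g_i$, and let
  $\fb = (g_1,\ldots,g_h,x_1^K,\ldots,x_d^K) \subseteq D$.
  Consider a discrete valuation ring $V$ between $D$ and $\Frac(D)$.
  If some $x_j$ is a unit in $V$, then $\fb V = V$.
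  If not, the absolute value of $V$ extends along the purely inseparable
  extension $\Frac(P)$ to an element of $\cV$, for which $|y_0^w| \le \mu^v$.
  In both cases $y_0^w \in \fb^vV$, so $y_0^w \in \overline{\fb^v}$ by
  \ref{fact:val}.

  An equation of integral dependence of degree $r$ now gives
  $y_0^{wi} \in \fb^{v(i-r)}$ for all $i \ge r$.
  Hence, for a large power $q$ of $p$, we have $y_0^q \in \fb^{l}$ with
  $l/q > \alpha$.
  Taking $q$-th roots in $P$, we write $y_0$ as a finite sum of terms
  \[
    b = a\prod_{i=1}^h g_i^{\beta_i}\prod_{j=1}^d x_j^{K\gamma_j},
    \qquad a \in P, \quad \beta_i,\gamma_j \in \tfrac{1}{q}\ZZ_{\ge 0}, \quad
    \sum_i \beta_i + \sum_j \gamma_j = \frac{l}{q} > h+\delta.
  \]
  Each term satisfies $|b| \le \mu^{l/q}$, and we lift it to $F_\alpha$ as
  follows.
  \begin{itemize}
    \item If some $\beta_i \ge 1$, then $b = g_ib'$ with
      $|b'| \le \mu^{l/q-1}$.
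      We lift $b$ to $\tilde f_i[b'] \in \tilde JF_{\alpha-1} \cap F_\alpha$.
    \item Otherwise $\sum_j \gamma_j > \delta$, so $K\gamma_j > N$ for some $j$.
      We lift $b$ to $[b] \in x_j^NA \cap F_\alpha$.
  \end{itemize}
  The difference between $y$ and the sum of these lifts lies in
  $F_\alpha \cap pA$.
  This ideal equals $pF_\alpha$ because $\norm{pz} = \norm{z}$, and
  \eqref{eq:skoda} follows.
\end{proof}

\section{Proofs of Theorems A, B, and C}\label{sect:proofs}
Since $I^{(1)} = I$, Theorem \ref{thm:a} is the case $s = 0$ of Theorem
\ref{thm:b}.
We begin by replacing symbolic powers with colon ideals in a complete local
ring.
The passage to a polynomial ring is the usual one from \cite{HH02}.
\begin{lemma}\label{lem:reduction}
  Let $R$, $I$, and $h$ be as in Theorem \ref{thm:a}.
  Let $\fm \subseteq R$ be a maximal ideal, and let $u \in I^{(M)}$ for some
  $M \ge 1$.
  Then there are a faithfully flat map from $R_\fm$ to a complete regular local
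  ring $(R',\fm R')$ with algebraically closed residue field, an ideal
  $J \subseteq R'$ generated by $h$ elements, and an element $c \in R'$ such that
  \[
    cu \in \overline{J^M} \qquad \text{and} \qquad
    (J^m : c^2) \subseteq I^{(m)}R' \quad \text{for all } m \ge 1.
  \]
\end{lemma}
\begin{proof}
  Let $\fp_1,\ldots,\fp_r$ be the maximal members of $\Ass_R(R/I)$.
  Let $S = R[T]$, and let $S'$ be the localization of $S$ at the complement of
  $\bigcup_\ell \fp_\ell S$.
  The maximal ideals of $S'$ are the $\fp_\ell S'$, and their residue fields
  $\kappa(\fp_\ell)(T)$ are infinite.
  Extending the residue field does not change analytic spread, so by
  \ref{fact:red} each $IS_{\fp_\ell S}$ has a reduction with $h$ generators.
  By the Chinese remainder theorem, there are $f_1,\ldots,f_h \in IS'$ that agree
  with these generators in $IS'/\fp_\ell IS'$ for every $\ell$.
  By Nakayama's lemma, they generate a reduction of $IS'$.
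  After clearing denominators, we may assume that $f_i \in IS$.

  Since $u \in I^MS'$ is integral over $(f_1,\ldots,f_h)^MS'$, there is an element
  $c \in S - \bigcup_\ell \fp_\ell S$ such that $cu$ is integral over
  $(f_1,\ldots,f_h)^MS$.
  Each $\fq \in \Ass_R(R/I^{(m)})$ is disjoint from $U$, hence is contained in
  some $\fp_\ell$.
  The associated primes of $S/I^{(m)}S$ are the ideals $\fq S$, so $c$ is a
  nonzerodivisor on $S/I^{(m)}S$.

  Every Noetherian local ring has a flat local extension that is complete, has
  algebraically closed residue field, and has the extended ideal as its maximal
  ideal \cite[Chapitre 0, Proposition 10.3.1]{EGAIII1}.
  Let $R'$ be such an extension of $S_{\fm S}$, and let $J = (f_1,\ldots,f_h)R'$.
  Then $R'$ is regular, and $c$ is a nonzerodivisor on $R'/I^{(m)}R'$ by flatness
  over $S$.
  As $J^m \subseteq I^{(m)}R'$, the lemma follows.
\end{proof}

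The next statement is the heart of the paper.
Note that the constant $L$ does not depend on the characteristic.
\begin{proposition}\label{prop:main}
  Fix integers $d,n,M,N \ge 1$ and $h,s_1,\ldots,s_n \ge 0$ with $M \ge s+nh$,
  where $s = \sum_i s_i$, and set $L = 2ndN^2M$.
  Let $(R,\fm)$ be a complete regular local ring of dimension $d$ with
  algebraically closed residue field, and let $J = (f_1,\ldots,f_h) \subseteq R$.
  Suppose $c,u \in R$ are such that $cu$ is integral over
  $\fq = J^M + \fm^L$, and set
  \[
    \fa_i = \bigl((J^{s_i+1} + \fm^N) : c^2\bigr)
    \qquad \text{and} \qquad \fa = \fa_1\fa_2\cdots\fa_n.
  \]
  \begin{enumerate}[label=$(\roman*)$]
    \item\label{main:i} We have $u \in \fa + \fm^N$.
    \item\label{main:ii} If $M > s+nh$ and $u \in \fm$, then
      $u \in \fm\fa + \fm^N$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  The hypothesis says that for some $r \ge 1$, we have
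  \begin{equation}\label{eq:integral}
    (cu)^r \in \sum_{i=1}^r \fq^i\,(cu)^{r-i}.
  \end{equation}
  In Steps 1--3, we assume that $R/\fm$ has characteristic $p > 0$ and use the
  notation of \S\ref{sect:prelims}.
  Put $K = 2ndN^2$, so that $L = KM$ and $\delta = dN/K = 1/(2nN)$.
  By Lemma \ref{lem:stable}, we can choose $L$-stable lifts $\tilde c$ and
  $\tilde u$ of $c$ and $u$, and define $\tilde J$ and $\mu$ as in \eqref{eq:mu}.

  \medskip\noindent\textbf{Step 1.}
  \textit{We have $\norm{\tilde c}\,\norm{\tilde u} \le \mu^M$.}\smallskip

  Fix $|\cdot| \in \cV$, and suppose that
  $\sigma \coloneqq \norm{\tilde c}\,\norm{\tilde u} > \mu^M$.
  Then $\norm{\tilde c}$ and $\norm{\tilde u}$ both exceed $\rho^L$, so stability
  gives $\sigma = |\tilde c_0\tilde u_0|$.
  The ideal $\tilde J^M + (x_1,\ldots,x_d)^LA$ maps onto $\fq B$, and its elements
  have norm at most $\mu^M$.
  Thus \eqref{eq:integral} lifts to an equation
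  \[
    (\tilde c\tilde u)^r = z + (p-\phi)y
    \qquad \text{with } y,z \in A \text{ and } \norm{z} < \sigma^r.
  \]
  Solving for $py$ shows that
  $\norm{y} = \norm{py} \le \max\{\sigma^r,\rho\norm{y}\}$, and hence
  $\norm{y} \le \sigma^r$.
  Reducing the equation modulo $p$ now gives the contradiction
  \[
    \sigma^r = |z_0 - \phi_0y_0| \le \max\{\norm{z},\rho\sigma^r\} < \sigma^r.
  \]

  \medskip\noindent\textbf{Step 2.}
  \textit{For real $\alpha \ge 0$, let
  $G_\alpha = \{a \in P : |a| \le \norm{\tilde u}^\alpha\}$, with $G_0 = P$.
  For an open ideal $\fb \subseteq R$, define the threshold
  \[
    t(\fb) = \inf\bigl\{\alpha \ge 0 : a^\sharp \in \fb B \text{ for all }
    a \in G_\alpha\bigr\} \in [0,\infty].
  \]
  Then, for all open ideals $\fb$ and $\fc$, we have
  \begin{enumerate}[label=$(\alph*)$]
    \item\label{t:a} $t(\fb\fc) \le t(\fb) + t(\fc)$;
    \item\label{t:b} $t(\fb) \ge 1 + t(\fm)$ if $u \notin \fb$;
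    \item\label{t:c} $t(\fa_i) \le (h+s_i+\delta)/M$ for every $i$.
  \end{enumerate}}\smallskip

  Note that the sets $G_\alpha$ decrease as $\alpha$ increases.

  For \ref{t:a}, let $\alpha > t(\fb)+t(\fc)$ and $a \in G_\alpha$.
  Choose $\theta \in \ZZ[1/p] \cap (0,1)$ with $\theta\alpha > t(\fb)$ and
  $(1-\theta)\alpha > t(\fc)$.
  Then $a^\sharp = (a^\theta)^\sharp(a^{1-\theta})^\sharp \in \fb\fc B$.

  For \ref{t:b}, suppose $a \in G_\alpha$ satisfies $a^\sharp \notin \fm B$.
  Such an element exists when $\alpha = 0$ and when $\alpha < t(\fm)$.
  By \eqref{eq:colon}, we have $(\fb B : u) = (\fb : u)B \subseteq \fm B$, so
  $ua^\sharp \notin \fb B$.
  Since $\fb$ contains a power of $p$, the element $ua^\sharp$ is congruent
  modulo $\fb B$ to a finite sum $\sum_j p^j(\tilde u_ja)^\sharp$.
  Hence $(\tilde u_ja)^\sharp \notin \fb B$ for some $j$.
  But $\tilde u_ja \in G_{1+\alpha}$, so $t(\fb) \ge 1+\alpha$.

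  For \ref{t:c}, note that $(h+s_i+\delta)/M < 2$.
  Let $(h+s_i+\delta)/M < \alpha \le 2$ and $a \in G_\alpha$. By Step 1,
  \[
    \norm{\tilde c^{\,2}[a]} \le \norm{\tilde c}^2\norm{\tilde u}^\alpha
    \le \bigl(\norm{\tilde c}\,\norm{\tilde u}\bigr)^\alpha \le \mu^{M\alpha}.
  \]
  Lemma \ref{lem:bs} gives $c^2a^\sharp \in (J^{s_i+1}+\fm^N)B$, and so
  $a^\sharp \in \fa_iB$ by \eqref{eq:colon}.

  \medskip\noindent\textbf{Step 3.}
  \textit{The proposition holds if $R/\fm$ has characteristic $p > 0$.}\smallskip

  By \ref{t:a} and \ref{t:c}, we have
  \begin{equation}\label{eq:threshold}
    t(\fa) \le \frac{1}{M}\Bigl(s+nh+\frac{1}{2N}\Bigr) \le 1 + \frac{1}{2N}.
  \end{equation}
  Suppose that \ref{main:i} fails.
  Since $u \notin \fa$, property \ref{t:b} and \eqref{eq:threshold} give
  $t(\fm) \le 1/(2N)$.
  Since $u \notin \fm^N$, properties \ref{t:b} and \ref{t:a} then give
  $1 \le t(\fm^N) \le Nt(\fm) \le 1/2$, which is absurd.

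  In \ref{main:ii}, we may assume $\fa \subseteq \fm$, as otherwise
  $u \in \fm = \fm\fa$.
  The first inequality in \eqref{eq:threshold} gives $t(\fa) < 1$, so
  $t(\fm) \le t(\fa)$ is finite.
  By \ref{t:a}, we have $t(\fm\fa) \le t(\fm) + t(\fa) < 1 + t(\fm)$.
  Therefore $u \in \fm\fa$ by \ref{t:b}.

  \medskip\noindent\textbf{Step 4.}
  \textit{The proposition holds if $R/\fm$ has characteristic zero.}\smallskip

  In this case $R = k[[x_1,\ldots,x_d]]$.
  Fix $r$ together with the integers in the statement.
  The right-hand side of \eqref{eq:integral} contains $\fm^{rL}$, and so do the
  ideals $\fm$, $J^{s_i+1}+\fm^N$, $\fa_i$, $\fa+\fm^N$, and $\fm\fa+\fm^N$.
  Thus the assertion ``for all $f_1,\ldots,f_h,c,u$, condition
  \eqref{eq:integral} implies \ref{main:i} and \ref{main:ii}'' concerns only the
  finite-dimensional algebra $k[x_1,\ldots,x_d]/(x_1,\ldots,x_d)^{rL}$.
  Written in the basis of monomials, it is a first-order sentence about the field
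  $k$, and the sentence is the same for all fields.
  (Membership in a product of ideals is a first-order condition because the
  number of summands needed is at most the dimension of the algebra.)
  By Step 3, this sentence holds in all algebraically closed fields of positive
  characteristic.
  The Lefschetz principle \cite[Corollary 2.2.10]{Mar02} says that any such
  sentence also holds in all algebraically closed fields of characteristic zero.
\end{proof}
\begin{remark}
  In the language of \cite{Sch12}, the ring $B$ is a version of the standard
  perfectoid cover of $R$, and $P$ plays the role of its tilt.
  We used nothing about these rings beyond what is proved in
  \S\ref{sect:prelims}.
  If $R$ has characteristic $p$, one can take $\phi = 0$.
  Then $B = P$, Teichm\"uller lifts are stable, and Steps 1--3 become a form of
  the Frobenius argument of \cite{HH02}.
\end{remark}

It remains to let $N$ tend to infinity.
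\begin{proof}[Proof of Theorems \ref{thm:b} and \ref{thm:c}]
  Let $M = s+nh$ for Theorem \ref{thm:b} and $M = s+nh+1$ for Theorem
  \ref{thm:c}, and let $u \in I^{(M)}$.
  It is enough to check the containments after localizing at a maximal ideal
  $\fm$.
  If $R_\fm$ is a field, then $I^{(m)}R_\fm = IR_\fm$ for all $m \ge 1$, and both
  are clear.
  Otherwise, choose $R'$, $J$, and $c$ as in Lemma \ref{lem:reduction}, and set
  $\fn = \fm R'$.

  Apply the Artin--Rees lemma to the submodule generated by $c^2$ in each
  $R'/J^{s_i+1}$.
  This gives an integer $N_0$ such that, for all $i$ and all $N \ge N_0$,
  \[
    \bigl((J^{s_i+1}+\fn^N) : c^2\bigr)
    \subseteq (J^{s_i+1} : c^2) + \fn^{N-N_0}
    \subseteq I^{(s_i+1)}R' + \fn^{N-N_0}.
  \]
  Since $cu \in \overline{J^M}$, Proposition \ref{prop:main} applies for every
  $N \ge 1$.
  In the case of Theorem \ref{thm:b}, part \ref{main:i} and Krull's intersection
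  theorem give
  \[
    u \in \bigcap_{N > N_0}\biggl(\prod_{i=1}^n I^{(s_i+1)}R' +
    \fn^{N-N_0}\biggr) = \prod_{i=1}^n I^{(s_i+1)}R'.
  \]
  In the case of Theorem \ref{thm:c}, we have $u \in I \subseteq \fm$, and the
  same argument with part \ref{main:ii} gives
  $u \in \fm\prod_{i=1}^n I^{(s_i+1)}R'$.
  Both containments descend along the faithfully flat map $R_\fm \to R'$.
\end{proof}

\end{document}
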